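\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\Proof}{\noindent{\bf Proof}\quad}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\N}{{\bf N}}
\newcommand{\R}{{\bf R}}
\newcommand{\PP}{{\bf P}}
\newcommand{\dd}{{\mathcal D}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}

\title{Dixmier's conjecture on systems of parameters\\
for binary forms of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, for all sufficiently large $n$, Dixmier's conjecture on the
degrees of a homogeneous system of parameters for the invariants of a
binary form of degree $n$. No system of parameters has a smaller
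product of degrees.
\end{abstract}

\section{Dixmier's degrees}
Write $V_n$ for the space of complex binary forms of degree $n\ge3$, and
$I$ for its algebra of $\SL(2,\C)$-invariants. A {\em homogeneous system
of parameters} (hsop) is a sequence of $n-2$ homogeneous invariants such
that $I$ is a finite module over the algebra they generate. By Hilbert
\cite{Hi} this means that their common zeros are just the
{\em nullforms}, the forms with a root of multiplicity $>n/2$.

Brouwer, Draisma and Popoviciu \cite{BDP} asked which sequences of
degrees occur. They found necessary divisibility conditions and settled
the question for $n\le8$. Consider the sequence
\[
\dd_n=\left\{\begin{array}{ll}
4,6,8,\ldots,2n-2 & \mbox{for odd $n$},\\
2,4,5,6,6,7,8,\ldots,n-1 & \mbox{for $n\equiv2\pmod4$},\\
2,3,4,\ldots,n-1 & \mbox{for $n\equiv0\pmod4$}.
\end{array}\right.
\]
Dixmier \cite{Di} conjectured in 1985 that $\dd_n$ occurs, provided that
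$n\ge15$ in the first case and $n\ge18$ in the second; see also
\cite[Conjecture 3.6]{BDP}. We prove this with at most finitely many
exceptions.

\begin{Theorem}\label{main}
There is an $n_0$ such that for every $n\ge n_0$ the algebra $I$ has a
hsop with degrees $\dd_n$.
\end{Theorem}

\begin{Corollary}
Let $n\ge n_0$.

(i) The nullforms are the common zeros of the invariants of positive
degree at most $n-1$ ($n$ even) or $2n-2$ ($n$ odd). These bounds are
sharp.

(ii) The product of the terms of $\dd_n$ divides the product of the
degrees of any hsop.

(iii) The Poincar\'e series of $I$, multiplied by
$\prod_{d\in\dd_n}(1-t^d)$, is a polynomial with nonnegative
coefficients.
\end{Corollary}
\Proof
For sharpness in (i), use $x^n+xy^{n-1}$. By \cite[Theorem 3.4]{BDP},
each prime power divides at least as many degrees of a hsop as terms of
$\dd_n$, which gives (ii). Part (iii) holds since $I$ is Cohen-Macaulay.
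\qed

\medskip
The conjecture is known for $n=4$ and $n=8$ \cite{Sh}. For $4\mid n$
Dixmier also proposed explicit invariants, and Abdesselam \cite{Ab}
proved that a related family, of degrees $2,\ldots,n/2+1$, is
algebraically independent. For the degrees needed to define the
nullforms, the general bound of Derksen \cite{De} gives $O(n^3)$. Our
proof does not compute $n_0$, and it does not decide whether Dixmier's
explicit invariants form a hsop.

We reduce the theorem to counting the degrees of the invariants that
survive on a cone in the quotient. Cones of large dimension are treated
with Castelnuovo's bound for curves (Sections \ref{s:cond} and
\ref{s:large}). For cones of bounded dimension we show that a
counterexample would have boundedly many monomials in suitable
coordinates, and then count lattice points (Section \ref{s:bounded}).
This step starts from the quadratic covariant of least order, as does
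Gordan's classical method (see \cite{We}). Forms with a root of
multiplicity close to $n/2$ are handled by expanding around a nullform
(Section \ref{s:root}); compare the Jacobian computation in \cite{Ab}.

\section{Dixmier's criterion}
Let $V=\mathrm{Spec}\,I$. We use the following result of \cite{Di},
which is also stated in \cite[\S5]{BDP}.

\begin{Proposition}\label{crit}
Positive integers $d_1,\ldots,d_{n-2}$ are the degrees of a hsop if, for
every choice of $q$ of them, the common zeros in $V$ of all invariants
of the chosen degrees form a set of codimension at least $q$. \qed
\end{Proposition}

For a form $f$, let $D(f)$ be the set of positive degrees in which some
invariant is nonzero at $f$. Define $D(Z)$ likewise for an irreducible
closed cone $Z\subseteq V$. These sets are closed under addition. Let
$c(Z)$ be the number of terms of $\dd_n$ that lie in $D(Z)$. Put
\[
k=n/2,\qquad \kappa=1\mbox{ ($n$ even)},\qquad
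\kappa=2\mbox{ ($n$ odd)},\qquad N=\kappa(n-1).
\]
There are no invariants of the degrees in $[1,N]$ that are absent from
$\dd_n$. So $c(Z)\ge|D(Z)\cap[1,N]|$.

\begin{Theorem}\label{count}
If $n$ is sufficiently large, then $c(Z)\ge\dim Z$ for every irreducible
closed cone $Z\subseteq V$.
\end{Theorem}

This implies Theorem \ref{main}. Indeed, a component $Z$ of a zero set
in Proposition \ref{crit} has $c(Z)\le n-2-q$. The rest of the paper
proves Theorem \ref{count}.

\section{Lowest weights}
A form of order (that is, degree in $x,y$) $m$ has {\em spin}
$\sigma=m/2$. The monomial $v_s=x^{\sigma+s}y^{\sigma-s}$ has
{\em weight} $s$, and $\theta$ is the operator with $\theta v_s=sv_s$.
For forms $F,G$ of spins $\sigma,\sigma'$ we write $[F,G]_\lambda$ for
their transvectant of spin $\lambda$. In classical notation this is
$(F,G)_l$ with $l=\sigma+\sigma'-\lambda$. It is defined when $l$ is an
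integer and $|\sigma-\sigma'|\le\lambda\le\sigma+\sigma'$. Put
$Q_\lambda(F)=[F,F]_\lambda$. We need three standard facts on
Clebsch-Gordan coefficients, see \cite[Chapter 8]{VMK} and \cite{Ko}.

\begin{itemize}
\item[(T1)] For $|s+s'|\le\lambda$, the transvectant
$[v_s,v_{s'}]_\lambda$ is a nonzero multiple of $v_{s+s'}$ whenever one
of these three monomials is a power of $x$ or of $y$.
\item[(T2)] $Q_\lambda(v_s)\ne0$ if and only if
$2|s|\le\lambda\le2\sigma$ and $2\sigma-\lambda$ is even.
\item[(T3)] For equal spins and fixed $\nu$ one has
$[v_s,v_{\nu-s}]_{|\nu|+i}=\omega_s\pi_i(2s-\nu)v_\nu$. Here
$\omega_s\ne0$, and the $\pi_i$ are orthogonal polynomials (Hahn
polynomials), with $\pi_i$ of degree $i$ and of the parity of $i$.
\end{itemize}

\noindent
(In (T1) Racah's sum has one term. A Regge symmetry reduces (T2) to the
case of three zero weights.) From (T3) and the three-term recurrence we
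get:
\begin{itemize}
\item[(a)] If $2s\ne\nu$, the coefficient is nonzero for $i\le1$, and it
does not vanish for both $i$ and $i+2$.
\item[(b)] If $F=\sum c_sv_s$, and the sequence $(c_sc_{\nu-s})_s$ has
exactly $i\ge1$ nonzero terms, then the weight $\nu$ occurs in some
$Q_\lambda(F)$ with $\lambda<|\nu|+i$.
\end{itemize}

Given $p\in\PP^1$, take coordinates such that $x$ vanishes at $p$. The
lowest weight $\nu_p(F)$ that occurs in a form $F\ne0$ depends only on
$p$, since $F$ vanishes at $p$ to order $\sigma+\nu_p(F)$. Call $F$
{\em unstable at $p$} if $\nu_p(F)>0$, and {\em semistable} if there is
no such $p$. Call $F$ {\em extreme} at $p$ if $|\nu_p(F)|=\sigma$, that
is, if $F$ is a power of $x$ or does not vanish at $p$. The lowest term
of a transvectant is the transvectant of the lowest terms whenever the
latter is nonzero.

By a {\em covariant of $f$} we mean the value at $f$ of a homogeneous
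covariant. Those of degree $e$ and order $m$ form a subspace $C_{e,m}$
of $V_m$.

\begin{Lemma}\label{pure}
Let $\nu=\nu_p(F)\ne0$ and $j\ge2$. Then $F$ has an extreme covariant
$P_j(F)$ of degree $j$ and lowest weight $j\nu$.
\end{Lemma}
\Proof
Take $P_2=Q_{2|\nu|}(F)$ and $P_3=[Q_\lambda(F),F]_{3|\nu|}$. Here
$\lambda=2|\nu|$ if $2|\nu|\ge\sigma$; otherwise $\lambda$ is the
integer in $[\sigma,\sigma+2)$ with $2\sigma-\lambda$ even. Apply (T1)
and (T2). For larger $j$ take products.
\qed

\begin{Lemma}\label{contract}
Let $F_i$ be covariants of $f$, of degrees $e_i$ and with lowest weights
$\nu_i\ne0$ at $p$. Let $x_i$ be positive integers with
$\sum x_i\nu_i=0$, where $x_i\ge2$ unless $F_i$ is extreme. Then
$\sum x_ie_i\in D(f)$.
\end{Lemma}
\Proof
Replace the $x_i$ copies of $F_i$ by one extreme covariant. The product
of those with $\nu_i>0$ is a power of $x$. The product of the others has
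the same order and does not vanish at $p$. So the two products pair
nontrivially.
\qed

\medskip
If $\nu_p(F)=0$, then $Q_0(F)\ne0$. Hence, if $F\in C_{e,m}$ is unstable
at $p$ and $0\ne F'\in C_{e',m'}$ is not, then
\begin{equation}\label{two}
\min D(f)\le2(em'+e'm).
\end{equation}

\section{The quadratic covariant of least order}
Recall Sylvester's theory of apolarity \cite[\S1.3]{IK}. The {\em rank}
$\rho$ of $0\ne F\in V_m$ is the least order of a form $A\ne0$ with
$A(\partial)F=0$. The $u$-th derivatives of $F$ span a space of
dimension $\min(u+1,\rho,m-u+1)$. Suppose that $\rho\le m/2$. Then $F$
is a sum of terms $\ell^{m-\rho_\ell+1}G_\ell$ with
$\sum\rho_\ell=\rho$, where $\ell$ runs through a set of linear forms,
the {\em support} of $F$. For each such $\ell$ the power
$\ell^{m-\rho+1}$ is a combination of derivatives of $F$.

Let $\langle\,,\rangle$ be the invariant pairing. For $A,A'$ of order
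$u$, the number $\langle A(\partial)F,A'(\partial)F\rangle$ is a linear
function of the $Q_\lambda(F)$ with $\lambda\le u$.

\begin{Lemma}\label{apolar}
Let $0\ne F\in V_m$ have rank $\rho$.

(i) If $\rho\le m/2$ and the support of $F$ has more than one element,
then $Q_\lambda(F)\ne0$ for some $\lambda<\rho$.

(ii) If $m\ge4$, and $(F,F)_l=0$ for all $l>b$, where $0\le b\le m/4$,
then $F$ has a root of multiplicity at least $m-b$.
\end{Lemma}
\Proof
(i) Powers of independent linear forms pair nontrivially.
(ii) The derivatives of order $m-b-1$ span an isotropic subspace of
$V_{b+1}$, so $\rho\le b/2+1$. By (i) the support has one element.
\qed

\medskip
Statements like (ii) are classical, cf.~\cite{We}. The next lemma is the
key to Section \ref{s:bounded}.

\begin{Lemma}\label{least}
Let $0\ne F\in V_m$, and let $h=Q_\lambda(F)$ be nonzero with $\lambda$
minimal.

(i) The rank of $h$ is at most $2(m+1)/(\lambda+1)$.

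(ii) Put $i=\lfloor\sqrt{m+1}\rfloor$. If $\lambda_1$ is an integer with
$\lambda\le\lambda_1\le m-2i$, then $Q_{\lambda'}(F)\ne0$ for some
$\lambda'$ with $\lambda_1<\lambda'\le\lambda_1+2i$.
\end{Lemma}
\Proof
We have $\mathrm{End}\,V_m=\bigoplus_{j=0}^mV_{2j}$, and the summands
are orthogonal for the trace form. The subspace
$E_j=V_0\oplus\cdots\oplus V_{2j}$ is spanned by the products of at most
$j$ elements of $\mathfrak{sl}_2$. So $E_jE_{j'}\subseteq E_{j+j'}$, and
for $j+j'\le m$ the top components multiply as binary forms, up to a
nonzero constant. Let $Y$ be the operator $G\mapsto\langle F,G\rangle F$.
Its component in $V_{2j}$ is a nonzero multiple of $Q_j(F)$.

(i) Let $\rho$ be the rank of $h$. If $A\in E_j$ and
$A'\in E_{\lambda-j}$ have top components $\bar A$ and $\bar A'$, then
$\tr(A'AY)$ is a nonzero multiple of $\langle h,\bar A\bar A'\rangle$.
It vanishes when $AF=0$. Hence $\dim E_jF-\dim E_{j-1}F$ is at least the
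rank of this bilinear form on $V_{2j}\times V_{2\lambda-2j}$. As
$\rho\le\lambda+1$, we get
\[
m+1\ \ge\ \sum_{j=0}^\lambda\min(2j+1,\rho,2\lambda-2j+1)
\ \ge\ \rho(\lambda+1)/2 .
\]

(ii) Since $\dim E_i=(i+1)^2>m+1$, some nonzero $A\in E_i$ kills $F$.
Let $X\ne0$ be the component of $Y$ in $E_{\lambda_1}$. Then $AX$ is a
nonzero element of $E_{\lambda_1+i}$, so $\tr(A'AX)\ne0$ for some
$A'\in E_{\lambda_1+i}$. But $\tr(A'AY)=0$. So $Y-X$ is not orthogonal
to $E_{\lambda_1+2i}$.
\qed

\begin{Proposition}\label{linear}
There is a constant $c_0$ such that $\min D(F)\le c_0m$ for every
semistable $F\in V_m$, $m\ge1$.
\end{Proposition}
\Proof
We claim that $F$ has a nonzero covariant of degree at most 4 that is
unstable or has order at most $4\sqrt{m+1}$. Let $h$ be as in Lemma
\ref{least}. If $\lambda+1<2\sqrt{m+1}$, take $h$. Otherwise $h$ has
rank $\rho\le\sqrt{m+1}\le\lambda$. If its support has one element, it
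is unstable. If not, apply Lemma \ref{apolar}(i) to $h$.

An unstable covariant gives $\min D(F)\le16m$ by (\ref{two}). Otherwise
use induction on $m$, noting that $16\sqrt{m+1}\le m$ for large $m$.
Small $m$ are covered by the choice of $c_0$.
\qed

\section{A generic form and its symmetries}
From now on suppose that Theorem \ref{count} is false. For infinitely
many $n$, choose a cone $Z$ of dimension $r$ with $c(Z)<r$. Fix a
nonprincipal ultrafilter on the set of these $n$. All objects depend on
$n$, and all statements are meant to hold for a set of $n$ in the
ultrafilter. So a nonnegative quantity is either bounded or tends to
infinity. Likewise a quantity is either {\em small}, that is, $o(n)$, or
{\em big}, that is, at least $cn$ in absolute value for a constant
$c>0$. Constants may depend on the chosen sequence of cones.

Let $\tilde Z\subseteq V_n$ be a component of the preimage of $Z$ that
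dominates $Z$. It is defined over a countable algebraically closed field
$K\subset\C$. Let $f\in\tilde Z$ be generic over $K$. Then
$D:=D(f)=D(Z)$. Covariants are covariants of $f$ unless stated
otherwise. Put
\[
a_p=-\nu_p(f),\qquad a=\min_p a_p ,
\]
so that $k-a$ is the largest multiplicity of a root of $f$. If $a=0$,
then $Z$ is the line through the image of $x^ky^k$ and $2\in D$, which
is no counterexample. So $a>0$. Then $f$ has at least three distinct
roots, its orbit is closed, and $\dim\tilde Z=r+3$.

The stabilizer $\Gamma$ of the line $\C f$ in $\mathrm{PGL}(2,\C)$ is
finite, of order $O(n)$. Its preimage in $\SL(2,\C)$ acts on $f$ by a
character $\chi$, say of order $g$. It acts on $C_{e,m}$ by $\chi^e$, so
$D\subseteq g\Z$. The forms of order $m$ with a given character span a
space of dimension at most $m/|\Gamma|+1$, since their ratios are
functions on $\PP^1/\Gamma$.

Suppose that $\Gamma$ is cyclic of order $t$. In suitable coordinates
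$f$ lies in the span $U$ of the $v_s$ with $s\equiv s_0\pmod t$, and $g$
is the order of $s_0/t$ modulo 1. So $g\mid\kappa t$. Call $f$
{\em tight} if $\Gamma$ is cyclic and $g=\kappa t$. Let $Y$ be a
component of $\tilde Z\cap U$ through $f$, and let $n_g$ be the number
of terms of $\dd_n$ divisible by $g$.

\begin{Lemma}\label{symm}
(i) If $f$ is tight, then $n_g=n/t+O(1)$ and $\codim_UY\le n_g-r$.

(ii) If $f$ is not tight, then $N/g\ge\frac43r-2$. If moreover $\Gamma$
is cyclic, then $N/g\ge r$. If $\Gamma$ is not cyclic, then
$g\le3\kappa$.
\end{Lemma}
\Proof
For $t=1$ we have $n_g=n-2$ and $Y=\tilde Z$. Let $t\ge2$. The diagonal
torus acts on $Y$, so $r+1\le\dim Y\le\dim U\le n/t+1$. If $f$ is not
tight, then $N/g\ge2(n-1)/t\ge n/t$, and (ii) follows. If $f$ is tight,
then $n_g=\lfloor(n-1)/t\rfloor\ge\dim U-1$, unless both $k$ and $-k$
are weights of $U$. That happens only for $t=2$ and $n\equiv2\pmod4$,
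and then $n_g=k=\dim U-1$.

For noncyclic $\Gamma$ we have $r\le n/|\Gamma|+1\le n/4+1$. The bound
on $g$ follows from the characters of the binary dihedral and polyhedral
groups.
\qed

\medskip
Call a covariant {\em low} if it is nonzero, of bounded degree, and of
small order.

\begin{Lemma}\label{low}
Let $r$ be bounded. Then $D$ has no small element, and all low
covariants are unstable at one and the same point. If some
$Q_\lambda(f)$ is low, then there is a constant $\eta>0$ such that all
nonzero $Q_\lambda(f)$ with $\lambda\le\eta n$ are unstable at that
point.
\end{Lemma}
\Proof
We have $\min D>N/r$, since $c(Z)<r$. Now use Proposition \ref{linear}
and (\ref{two}).
\qed

\section{The conductor}\label{s:cond}
We show that $D$ contains all multiples of $g$ from an early point on.
The first ingredient is a theorem of Olver \cite{Ol}, in the form given
in \cite{BO}.

\begin{Lemma}\label{olver}
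Let $F$ have at least three distinct roots. Put $H=(F,F)_2$,
$T=(F,H)_1$ and $T'=(F,T)_1$. Then $T^2/H^3$ is not constant. Together
with $T'/H^2$ it generates the field of rational functions on $\PP^1$
that are invariant under the stabilizer of $\C F$. \qed
\end{Lemma}

\begin{Lemma}\label{base}
There is a constant $e_0$ with the following property. For each even
$e\ge0$ there is an $m=2ea+O(n)$ such that $C_{e+e_0,m}$ is nonzero and
has a base divisor of degree $O(n)$. The implied constants do not depend
on $e$.
\end{Lemma}
\Proof
Define the {\em excess} of a covariant as its spin minus $a$ times its
degree. The covariant $h=Q_{2a}(f)$ is nonzero and has excess 0. The
form $F=f^2h$ is semistable, since $\nu_q(h)\le2a\le2a_q$ for all $q$.
Let $M$ be the largest multiplicity of a root of $F$.

For each point $q$ we construct two covariants $A_q$, $B_q$ that do not
vanish at $q$. They have even degree and even excess, the excess of
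$A_q$ lies in $[0,O(M)]$, and that of $B_q$ lies in $[-O(M),0]$. Take
$A_q=Q_{2a_q}(f)$. Put $\nu=\nu_q(h)$. If $\nu\le0$, take
$B_q=Q_{-2\nu}(h)$, whose excess is $-2\,\mathrm{ord}_q\,h$. There is at
most one $q$ with $\nu>0$, and if there is one, then
$M\ge\max(2k-2a,2a)\ge k$. In that case put
\[
\beta=\min(\lfloor2a_q/\nu\rfloor,\lceil k/a\rceil)\ge1,\qquad
B_q=Q_{2(2a_q-\beta\nu)}(f^2h^\beta).
\]
This has degree $4+4\beta=O(n/a)$. Its spin is at most $4a$ or at most
$4k\le4\beta a$, so its excess lies in $[-O(n),0]$.

Multiply copies of $A_q$ and $B_q$, using $B_q$ whenever the excess so
far is positive. Stop before the degree exceeds $e$, and fill up with
factors $h$. We get a covariant $N_q$ of degree $e$ and excess $2y_q$,
where $|y_q|\le cM$ for an integer constant $c$. Except at one point, at
most one factor $h$ was needed. So $\sum_q\mathrm{ord}_q\,N_q=O(n)$.

By (T2) we have $(F,F)_{2i}\ne0$ for $0\le i\le M$. Products of $3c$ of
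these give nonzero covariants $R_i$, $0\le i\le3cM$, of degree
$e_0=24c$. They have order $O(n)$, and the excess of $R_i$ is that of
$R_0$ minus $2i$. For fixed $i\in[cM,2cM]$, the covariants
$N_qR_{i+y_q}$ all have the same degree and order. Finally,
\[
\sum_{i=cM}^{2cM}\ \sum_q\mathrm{ord}_q\,R_{i+y_q}\ \le\
\sum_{i=0}^{3cM}\ \sum_q\mathrm{ord}_q\,R_i\ =\ O(nM).
\]
So for some $i$ the inner sum on the left is $O(n)$.
\qed

\begin{Proposition}\label{cond}
Suppose that $\rho=\dim C_{e_1,m_1}\ge2$, where $e_1$ is bounded and
$m_1=O(a)$. Then $D$ contains all multiples of $g$ beyond a bound that
is $O(n/(\rho|\Gamma|))$.
\end{Proposition}
\Proof
Put $b=\lceil n/a\rceil$. Multiply together the space of Lemma
\ref{base} for the even number $2Eb$, then $b$ copies of $C_{e_1,m_1}$,
and finally the span of the covariants $H^3,T^2,HT'$ of $f$. This gives
a space $W\subseteq C_{e,m}$ with $e=O(n/a)$ and $m=O(n)$. If the
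constant $E$ is large, then $m\ge n$, and the base divisor of $W$ has
degree at most $m/100$.

By Lemma \ref{olver}, $W$ maps $\PP^1/\Gamma$ birationally onto a curve
of degree $\delta$, where $0.99m\le\delta|\Gamma|\le m$. The curve spans
a projective space of dimension $\rho'\ge b(\rho-1)$. Let $W^j$ be the
span of the $j$-fold products. Castelnuovo's bound \cite[III.2]{ACGH}
says that
\[
\dim W^j-\dim W^{j-1}\ge\min(\delta,\,j(\rho'-1)+1),
\]
and the minimum equals $\delta$ once $j\ge2\delta/\rho'$. Since
$(\rho-1)|\Gamma|\le m_1=O(a)$, there is a $j_0=O(a/(\rho|\Gamma|))$
such that
\begin{equation}\label{dense}
\dim W^j\ge0.98\,jm/|\Gamma|\qquad\mbox{for }j\ge j_0 .
\end{equation}

Next choose a cyclic subgroup $\Gamma_0\subseteq\Gamma$ of index at most
60 that fixes a point $p$ with $a_p\le3a$. If $|\Gamma|\le60$, take
$\Gamma_0=1$. Otherwise take the group of rotations of the cyclic or
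dihedral group $\Gamma$. For $a\ge k/3$ either of its fixed points will
do. For $a<k/3$, a root of multiplicity $k-a$ has an orbit of size at
most 2, so it is fixed.

Let $d$ be a multiple of $g$, and write $d=2je+d'$ with $2\le d'<2e+2$.
The covariant $G=P_{d'}(f)$, formed at $p$, has spin
$\sigma=d'a_p=O(n)$ and lowest weight $-\sigma$. For $j$ larger than a
constant, consider the bilinear form
\[
B(F,F')=\langle[F,F']_\sigma,G\rangle
\]
on $V_{jm}$. By (T1), $B(v_s,v_{s'})$ is nonzero for $s+s'=\sigma$, and
it vanishes for $s+s'>\sigma$. So an element of the kernel of $B$ has
lowest weight less than $\sigma-jm/2$.

Let $X\supseteq W^j$ be the subspace of $V_{jm}$ with character
$\chi^{je}$. Since $\chi^d=1$, it is $B$-orthogonal to the other
isotypic components. The lowest weights of its elements lie in one class
modulo $|\Gamma_0|$. Hence $B$ has corank at most
$\sigma/|\Gamma_0|+1=O(n/|\Gamma|)$ on $X$. A subspace of $X$ on which
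$B$ vanishes therefore has dimension at most
$jm/(2|\Gamma|)+O(n/|\Gamma|)$. By (\ref{dense}), $B$ does not vanish on
$W^j$ once $j$ exceeds a constant times $j_0$. Then $d\in D$. Finally,
$j_0e=O(n/(\rho|\Gamma|))$.
\qed

\medskip
The next lemma supplies a large $\rho$.

\begin{Lemma}\label{ode}
Suppose that the coefficients of $F\in V_m$ have transcendence degree
$r'\ge10$ over $K$. Then $F$ has at least $r'/10$ independent cubic
covariants of the same order.
\end{Lemma}
\Proof
Put $j=6\lfloor r'/10\rfloor\le m$. The cubic covariants of $V_m$ of
order $3m-2j$ form a space of dimension $j/6+1$, the number of
partitions of $j$ into twos and threes. Suppose that a nonzero one
vanishes at $F$. In an affine coordinate $z$, this is an algebraic
differential equation of order at most $j$ for $F(z)$. Its coefficients
lie in a field $K'\subset\C$ of transcendence degree at most $j/6+1$
over $K$. So $z$ and the derivatives of $F(z)$ generate a field of
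transcendence degree at most $j+1$ over $K'$. That field contains the
coefficients of $F$. Thus $r'\le0.7r'+2$, which is false.
\qed

\section{A root of multiplicity close to $n/2$}\label{s:root}
In this section $a$ is small. Let $p$ be a root of multiplicity $k-a$.
After a change of coordinates and a scaling we have
\[
f=v_{-a}+\sum_{i=2}^{k+a}u_iv_{-a+i}.
\]
Regard the $u_i$ as coordinates on an affine space with origin $v_{-a}$.
The diagonal torus, combined with scalars, acts on it and gives $u_i$
the weight $i$. On this space, the coefficient of weight $i-ea$ of a
covariant of degree $e$ is homogeneous of weight $i$. So the linear part
of that coefficient is a multiple of $u_i$. A covariant of degree $e$
and spin less than $ea$ vanishes at the origin.

Let $Y_0$ be the closure over $K$ of the torus orbit of $f$. It lies in
$\tilde Z$, contains the origin, and has dimension at least $r$. Define
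the {\em initial monomial} of a polynomial by first taking its part of
lowest degree, and then the lexicographically largest monomial for
$u_2<u_3<\cdots$. The initial ideal of $Y_0$ has dimension $\dim Y_0$.
So there is a set $J$ of at least $r$ indices such that no monomial in
the $u_i$, $i\in J$, lies in that ideal. An invariant with such an
initial monomial has its degree in $D$. Put $L=\max J$.

\begin{Lemma}\label{phi}
For each $i$ there is a covariant $\Phi_i$ of $V_n$, of even degree
$e_i$ and spin $\sigma_i=|i-e_ia|$, that vanishes at the origin and
whose linear part involves $u_i$. If $i>20a$, then
$i-e_ia\ge i/2-6a$. If $i\le20a$, then $e_i\le24$ and $i<e_ia$.
\end{Lemma}
\Proof
Let $\lambda\in\{|i-2a|,|i-2a|+1\}$ have the parity of $n$. By (T3a) the
linear part of $Q_\lambda$ involves $u_i$. If $i\le4a-2$, then
$\lambda<2a$, and we put $\Phi=Q_\lambda$. Otherwise put
\[
j=\lceil i/4a\rceil,\qquad \Phi=[Q_\lambda,(Q_{2a})^j]_{2a(j+1)-2}.
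\]
At the origin $(Q_{2a})^j$ is a power of $y$. So by (T1) the first
factor contributes a nonzero multiple of $u_i$ to the linear part of
$\Phi$. The second factor contributes only if $i\le4a$. Then $\Phi$ is
the Hessian of $Q_{2a}$, and the two contributions are equal.

In all cases $\Phi$ has even degree $e$ and spin $\sigma<ea\le i/2+4a$.
So it vanishes at the origin, and its linear part involves $u_i$. For
$i>20a$ take $\Phi_i=[\Phi,Q_{\lambda'}]_{i-(e+2)a}$, where
$\lambda'\in\{\sigma,\sigma+1\}$ has the parity of $n$. For $i\le20a$
take $\Phi_i=[\Phi,P_{12}]_{(e+12)a-i}$, where $P_j$ is the covariant of
Lemma \ref{pure} for $v_{-a}$. Now use (T1) and (T2).
\qed

\begin{Lemma}\label{Lsmall}
We have $L=O(a)$.
\end{Lemma}
\Proof
Suppose that $L/a\to\infty$. For $i>20a$ the variable $u_i$ occurs in
the linear part of the coefficient of highest weight of $\Phi_i$. Hence
the invariant
\[
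\langle\Phi_i^{\kappa a},P_{\kappa\sigma_i}\rangle
\]
has initial monomial $u_i^{\kappa a}$. Its degree is $\kappa i$.

For $i\le20a$ the variable $u_i$ occurs in the linear part of the
coefficient of lowest weight of $\Phi_i$. The linear part of $\Phi_i$
involves only indices that are $O(a)$, and that of $\Phi_L$ only indices
at most $L$. Hence the invariant
\[
\langle\Phi_L^{\kappa a},
\Phi_i^{\kappa a}P_{\kappa(\sigma_L-\sigma_i)}\rangle
\]
has initial monomial $(u_Lu_i)^{\kappa a}$. Its degree is $\kappa(L+i)$.

As $i$ runs through $J$, these degrees are distinct elements of $D$, all
at most $\kappa(k+21a)\le N$. So $c(Z)\ge r$, a contradiction.
\qed

\begin{Proposition}\label{heavy}
If $a$ is small, then $r\to\infty$, and some quadratic covariant of
order $O(a)$ has coefficients of transcendence degree at least $(r-1)/2$
over $K$.
\end{Proposition}
\Proof
Take $\lambda=O(a)$ of the parity of $n$, with $\lambda\ge L+2a$. By
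(T3a) the coefficients of $Q_\lambda(f)$ and $Q_{\lambda+2}(f)$ together
determine $u_2,\ldots,u_L$ recursively. The $u_i$ with $i\in J$ are
algebraically independent on $Y_0$, so their values at $f$ have
transcendence degree at least $r-1$. This proves the second claim.

Suppose that $r$ is bounded. The covariant $Q_{2a}(f)$ is low and does
not vanish at $p$. So the point $p'$ of Lemma \ref{low} differs from
$p$. Choose a new coordinate $y$ vanishing at $p'$. Then low covariants
have only negative weights. If $f$ had a small weight $s\ge0$, then by
(T3b) the weight $2s$ would occur in a low covariant. So $f=f_-+f_+$,
where the weights of $f_+$ are big and positive, and $f_-$ has lowest
weight $-a$ and highest weight $-a_1<0$. The covariants of $f$ and $f_-$
of degree at most 3 and small order agree.

If $a_1=a$, then the new coordinates are the old ones up to scaling, and
$u_i=0$ at $f$ for all small $i$. This contradicts $L\in J$. So $a_1<a$.

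We now take lowest weights at $p'$. That of $f$ is $-b$, where $b\le k$
is big. Products of $P_2(f_-)$ and $P_3(f_-)$ give, for each $e\ge2$, an
extreme covariant of $f$ of degree $e$ and lowest weight $ea_1$. By (T2)
the covariant $Q_{2a+2}(f)$ has roots at $p$ and $p'$, and $2(a-a_1)>0$
further roots. So its covariants $H^3$ and $T^2$ are independent, by
Lemma \ref{olver}. Some combination $G$ of them has degree 12 and a
small lowest weight $w>12a_1$.

Let $\epsilon\in\{1,2\}$ be minimal with $\epsilon\kappa a_1\ge2$. Apply
Lemma \ref{contract} to $\epsilon\kappa a_1$ copies of $f$, to
$\kappa a_1j$ copies of $G$, and to the extreme covariant of degree
$\kappa(\epsilon b-jw)$. It follows that
\[
\epsilon\kappa(a_1+b)-\kappa j(w-12a_1)\in D
\qquad\mbox{for }4\le j\le b/w-2 .
\]
These numbers are at most $N$; if $\epsilon=2$, use $\kappa a_1=1$.
There are unboundedly many of them, a contradiction.
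\qed

\section{Cones of unbounded dimension}\label{s:large}
We need some invariants of bounded degree. Write $c_s$ for the
coefficient of $v_s$ in a general form of order $n$.

\begin{Lemma}\label{cubic}
Let $n$ be even, and let $\lambda$ be a fixed positive multiple of $6$,
or let $\lambda=0$ and $4\mid n$. Then there is a cubic covariant
$T_\lambda$ of $V_n$, of spin $\lambda$, whose coefficient of weight
$-\lambda$ contains each monomial $c_{s_1}c_{s_2}c_{s_3}$ with bounded
$s_i$ and $s_1+s_2+s_3=-\lambda$.
\end{Lemma}
\Proof
Choose an even $M\in[k-\lambda,k-\lambda/3]$, and put
$j=k-\lambda/3-M$. Let $\Delta$ be the Vandermonde determinant in
$z_1,z_2,z_3$, and put $E=\prod_i(3z_i-z_1-z_2-z_3)$. The polynomial
$\Delta^ME^j$ is symmetric and translation invariant. It has degree
$3k-\lambda$, and degree at most $n$ in each variable. By the symbolic
method it is the source of a cubic covariant of spin $\lambda$.

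The coefficient in question is a nonzero multiple of that of
$\prod z_i^{k+s_i}$ in $\Delta^ME^j$. Up to sign this is the mean of
$|\Delta|^ME^j\prod z_i^{M-k-s_i}$ over the torus $|z_i|=1$. As
$M\to\infty$, the weight $|\Delta|^M$ concentrates equally on the two
circles of equilateral triples. There $E=27z_1z_2z_3$. So the mean,
divided by that of $|\Delta|^M$, tends to
$27^j\cos(2\pi(s_2+2s_3)/3)\ne0$.
\qed

\begin{Lemma}\label{small}
Let $t\ge1$, $s_0$ and $d\ge4$ be bounded, with $ds_0\equiv0\pmod t$.
Let $U\subseteq V_n$ be the span of the $v_s$ with
$s\equiv s_0\pmod t$. Suppose that $t$ is odd if $d$ is odd. Then the
codimension in $U$ of the common zeros of the invariants of degree $d$
tends to infinity.
\end{Lemma}
\Proof
Put $q=\lfloor d/2\rfloor$. A {\em block} is a set of $d$ bounded
weights of $U$ with sum zero, divided into $q$ groups. The groups are
pairs, except that the first is a triple if $d$ is odd (in which case
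$n$ is even). We require that their sums $\nu_1,\ldots,\nu_q$ satisfy
$0>\nu_1>\cdots>\nu_{q-1}$, with gaps at least 2. For even $n$ we
require all $\nu_l$ to be even, and $6\mid\nu_1$ if $d$ is odd. For odd
$n$ we require $\nu_2,\ldots,\nu_q$ to be odd. These conditions are
compatible with the congruences modulo $t$, and they allow $|\nu_1|$ to
be as large as we please.

Put $\lambda_l=|\nu_l|$, except that $\lambda_1=|\nu_1|+1$ if $n$ is odd
and $\nu_1$ is even. Put $\Theta_l=Q_{\lambda_l}$ for a pair, and
$\Theta_1=T_{\lambda_1}$ for the triple. Attach to the block the
invariant
\[
\big\langle[\Theta_1,\Theta_2\cdots\Theta_{q-1}]_{\nu_q},
\Theta_q\big\rangle
\]
of degree $d$.

Take any fixed number $R$ of blocks, such that in each block $|\nu_1|$
exceeds all $\lambda_l$ of the earlier blocks. Spread out the weights
within the groups, so that a sum of two or three of the chosen weights
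exceeds all $\lambda_l$ in absolute value unless they form a group.
Restrict to the span of the corresponding $v_s$.

The invariant of a block then involves only that block and earlier ones.
It contains the product of the variables of its own block. Indeed,
comparing weights with spins shows that group $l$ must come from
$\Theta_l$ (up to a symmetry when $d=4$), and the coefficient is nonzero
by (T1), (T3a) and Lemma \ref{cubic}. By scaling the blocks at different
rates, the $R$ invariants degenerate to nonzero polynomials in disjoint
sets of variables. So they cut out a set of codimension $R$ in this
subspace, and hence of codimension at least $R$ in $U$.
\qed

\begin{Proposition}\label{large}
The dimension $r$ is bounded, and $a$ is big.
\end{Proposition}
\Proof
By Proposition \ref{heavy} it suffices to exclude $r\to\infty$. Apply
Lemma \ref{ode} to $f$ if $a$ is big, and to the covariant of
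Proposition \ref{heavy} if $a$ is small. Then Proposition \ref{cond}
shows that $D$ contains all multiples of $g$ beyond a bound
$d_0=O(n/(r|\Gamma|))$, which is small.

If $f$ is not tight, then $c(Z)\ge(1-o(1))N/g-1>r$ by Lemma \ref{symm}.
So $f$ is tight, and $r>c(Z)\ge n_g-d_0/g-1$. Also $n_g=n/t+O(1)$ and
$n_g\ge r$. It follows that $r\ge(1-o(1))n/t$, and hence that $d_0$ is
bounded. If $t\to\infty$, then $d_0<g$ and $c(Z)=n_g\ge r$. So $t$ is
bounded. Then $n_g-r$ is bounded, and hence so is $\codim_UY$.

By Lemma \ref{small}, $D$ now contains every multiple $d\ge4$ of $g$. So
among the terms of $\dd_n$ divisible by $g$, only 2 and 3 can be missing
from $D$. Say that $j$ of them are missing. Then $\codim_UY\ge j$.
Indeed, for $t=1$ the invariants of degrees 2 and 3 are irreducible. For
$t=2$ the invariant of degree 2 is nonzero on $U$. For $t=3$ the
invariant of degree 3 is nonzero on $U$, by Lemma \ref{cubic}. Now Lemma
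\ref{symm} gives $c(Z)=n_g-j\ge r$, a contradiction.
\qed

\section{Cones of bounded dimension}\label{s:bounded}
It remains to treat the case where $r$ is bounded and $a$ is big. From
now on all covariants have bounded degree, although Lemma \ref{contract}
will be applied to many copies of them. Recall that $D$ has no small
element, and fewer than $r$ elements in $[1,N]$.

\begin{Lemma}\label{rank}
The order of $\Gamma$ is small, and for bounded $e$ the dimension of
$C_{e,m}$ is bounded.
\end{Lemma}
\Proof
Suppose that $|\Gamma|$ is big. By Lemma \ref{olver} and Proposition
\ref{cond}, $D$ contains all multiples of $g$ beyond a constant. So $g$
is big, $\Gamma$ is cyclic, and $D$ contains all positive multiples of
$g$. Then $c(Z)\ge r$ by Lemma \ref{symm}. Hence $|\Gamma|$ is small,
and so is $g$. If $\dim C_{e,m}\to\infty$, then Proposition \ref{cond}
gives a small element of $D$.
\qed

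\subsection{A big positive weight}
\begin{Proposition}\label{positive}
Some covariant has a big positive lowest weight at some point.
\end{Proposition}
\Proof
Let $h=Q_\lambda(f)$ be nonzero with $\lambda$ minimal.

\medskip\noindent{\em Case 1: $\lambda$ is big.}
By Lemma \ref{least}(i) the rank $\rho$ of $h$ is bounded. If the
support of $h$ has one element, we are done. Otherwise $h$ has a low
quadratic covariant. Let $x$ vanish at the point of Lemma \ref{low}.

Suppose that two elements $\ell_1,\ell_2$ of the support are not
multiples of $x$. Choose $A_i$ of order $\rho-1$ with
$A_i(\partial)h=\ell_i^{2\lambda-\rho+1}$. Then
$\langle\partial_y^\rho A_1(\partial)h,
\partial_y^\rho A_2(\partial)h\rangle\ne0$. But this number depends only
on the coefficients of negative weight of the quadratic covariants of
$h$ of spin less than $2\rho$, and those are zero. So we may assume that
the support is $\{x,y\}$.

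All weights of $h$ now lie within $\rho$ of $\pm\lambda$. Let $-\nu$ be
the lowest. By (T3b), each sum of a positive and a negative weight of
$h$ occurs in a low covariant. So all positive weights of $h$ exceed
$\nu$. By Lemma \ref{least}(ii) there is a low covariant $G=Q_\beta(h)$
with $\beta>2\rho$. Its weights lie in $[1,\rho]$; let $w$ be the
lowest. The covariant $[h,G]_{\nu-w}$ is nonzero by (T1). Its spin is
too small to receive a contribution from the positive weights of $h$. So
all its weights are $-\nu+O(1)$, and it has a big positive lowest weight
at the point $y=0$.

\medskip\noindent{\em Case 2: $\lambda$ is small.}
Take the point $p$ and the constant $\eta$ from Lemma \ref{low}. Suppose
that no covariant has a big positive lowest weight at $p$. Let $w\ge1$
be the least lowest weight of a nonzero $Q_\mu(f)$ with $\mu\le\eta n$,
and let $h_0$ attain it. Then $w$ is small.

For a covariant $F$ of degree $e$ and big negative lowest weight $-\nu$,
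put
\[
\Lambda(F)=ew+2\nu .
\]
We can make $F$ extreme without increasing $\Lambda(F)$. Indeed, by
Lemma \ref{least}(ii) there is a nonzero $G=Q_\mu(f)$ with $\mu$ big and
$\mu\le\min(\eta n,\nu/2)$. Its lowest weight $w'\ge w$ is small. If $F$
has spin $\sigma$, put $j=\lfloor\sigma/\mu\rfloor$ and replace $F$ by
$[F,G^j]_{\nu-jw'}$. This lowers $\Lambda$ by $2j(w'-w)$.

\medskip\noindent{\em Claim: a covariant $G_1$ of degree $e_1$ with small
positive lowest weight $w_1$ satisfies $2w_1\le e_1w$.}

Suppose that $\delta=2w_1-e_1w>0$. After squaring $G_1$ we may assume
that $w_1$ is an integer. Make $f$ extreme. This gives a covariant $F$
of degree $e$ and big lowest weight $-\nu$, with $\Lambda(F)\le w+n$.
Apply Lemma \ref{contract} to $\alpha$ copies of $F$, $\beta$ copies of
$h_0$ and $\gamma$ copies of $G_1$. It shows that
\[
(\alpha\Lambda(F)-\gamma\delta)/w\in D\qquad\mbox{whenever }
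\alpha\nu=\beta w+\gamma w_1\mbox{ and }\beta,\gamma\ge2 .
\]
If $\delta>w/10$, take $\alpha=\kappa w$ and $\gamma=jw$ with
$40\le j\le\nu/w_1-2$. If $\delta\le w/10$, then $\gcd(w,w_1)\le w/10$,
because this gcd divides $\delta$. Take for $\alpha$ a multiple of
$2\gcd(w,w_1)$ in $[w/4,w/2]$. There are then at least
$\nu/(4w_1)-O(1)$ solutions $(\beta,\gamma)$. In both cases we find
unboundedly many elements of $D$ in $[1,N]$. This proves the claim.

\medskip
In particular $w'=w$ above, so that making $F$ extreme preserves
$\Lambda(F)$. With $G$ as above, $Q_{2w}(G)$ is a multiple of $x^{4w}$.
Its Jacobian with $Q_{2w+2}(G)$ is $x^{8w+1}y$, for a suitable choice of
$y$. So $x^{8w}$ and $x^{8w+1}y$ are covariants of degree 8. Combining
multiplication by the first with the Jacobian with the second, we see
that $x^{8w}(\theta-c)F$ is a covariant for every covariant $F$ and
every $c\in\C$.

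Let $b_1<b_2<\cdots$ be the weights of $f$ in these coordinates. For
bounded $j$ we can kill the first $j-1$ of them. We get a covariant
$F_j$ of degree $1+8(j-1)$ and lowest weight $b_j+4w(j-1)$. So $b_j$ is
not big and positive. If $b_j$ is small, then $2b_j\ge w$ by (T3b), and
$2b_j\le w$ by the claim. So at most one such $b_j$ is small. But the
highest weight of $f$ is at least $a$, which is big. It follows that
$b_j$ exists, and is big and negative, for every bounded $j$.

Make the $F_j$ extreme. Then $\Lambda(F_j)=w+2|b_j|$. Using $\kappa w$
copies of $F_j$, together with copies of $h_0$, we find
$\kappa(w+2|b_j|)\in D$. So, for any fixed $R$, all but $r$ of the
numbers $2|b_1|,\ldots,2|b_R|$ lie in $[n-w,n]$. They fill a set $A$ of
at least $R-r-1$ residues modulo $w$.

By a theorem of Shepherdson \cite{She}, for any nonempty
$A\subseteq\Z/w\Z$ some nonempty sum of at most $\lceil w/|A|\rceil$
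elements of $A$, repetitions allowed, is zero. Take two copies of $F_j$
for each term of such a sum, and balance the weight with copies of
$h_0$. This gives an element of $D$ that is at most
\[
\frac{2w}{|A|}\cdot\frac{2(w+n)}w\ \le\ \frac{8n}{R-r-1}.
\]
For large $R$ this contradicts $\min D>N/r$.
\qed

\subsection{Boundedly many monomials}
\begin{Proposition}\label{sparse}
In suitable coordinates the set $S$ of weights of $f$ has bounded size.
Moreover, there is a covariant $x^\alpha$, of degree $e_0$ say, such
that $x^\alpha v_\nu$ is a covariant of degree $e+e_0$ whenever $v_\nu$
occurs in a covariant of degree $e$.
\end{Proposition}
\Proof
Let $p$ be the point of Proposition \ref{positive}. The covariant
$F=Q_{2a_p}(f)$ has big order $m$ and does not vanish at $p$. By Lemma
\ref{pure} and taking a power, there is a covariant $x^M$ with
$M\ge2m$. For any form $G$, the transvectant $(G,x^M)_i$ is a multiple
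of $x^{M-i}\partial_y^iG$.

Let $i_l-m$ be the lowest weight of $(F,F)_l$, with $i_l=\infty$ if this
covariant is zero. Then $i_l\ge l$. The covariants
$((F,F)_l,x^M)_{m-l}$ all have the same degree and order. When
$i_l\le m$, the lowest weight of this covariant is $i_l-m+M/2$. So by
Lemma \ref{rank} the $i_l\le m$ take boundedly many values. Hence there
are a small $b$ and a big $\beta\le m/2$ such that each $i_l$ is at most
$b$ or larger than $2\beta$. In particular $i_l>2\beta$ for $l>b$.

Write $F=\sum\binom mi\varphi_ix^iy^{m-i}$, and let $\varphi$ be the
linear form $z^i\mapsto\varphi_i$. What we just found says that
$\varphi\otimes\varphi$ kills all multiples of $(z_1-z_2)^{b+1}$ of
total degree at most $2\beta$. So the form
\[
F_0=\sum_{i\le\beta}\binom\beta i\varphi_ix^iy^{\beta-i},
\]
which is a multiple of $\partial_y^{m-\beta}F$, satisfies
$(F_0,F_0)_l=0$ for $l>b$. By Lemma \ref{apolar}(ii) it has a root of
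multiplicity $\beta-b'$, where $b'\le b$. This root is not $p$, and we
choose $y$ to vanish there. Then $\varphi_{b'}\ne0$, and $\varphi_i=0$
for $b'<i\le\beta$.

By (T1), the covariant $(F,F)_{2b'}$ is therefore a nonzero multiple of
$y^{2m-4b'}$ plus terms divisible by $x^{\beta-2b'+1}$. Transvecting
with $x^M$, we obtain the monomials $x^\alpha(xy)^j$, for
$0\le j\le\beta-2b'$, as covariants of one degree $e_0$. Here
$\alpha=M-2m+4b'$.

On forms of order at least $j$, the map $G\mapsto(G,x^\alpha(xy)^j)_j$
is $x^\alpha$ times a polynomial in $\theta$. This polynomial has degree
exactly $j$, since all terms of the transvectant contribute to its
leading coefficient with the same sign. Hence $x^\alpha\pi(\theta)G$ is
a covariant, for every covariant $G$ and every polynomial $\pi$ of
degree at most $\beta-2b'$. Taking $G=f$ and using Lemma \ref{rank}, we
see that $|S|$ is bounded. Then every covariant has boundedly many
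weights, and a suitable $\pi$ isolates any one of them.
\qed

\medskip
For $z\in\R^S$ put $|z|=\sum z_s$ (the {\em length}) and
$\mathrm{wt}(z)=\sum sz_s$. Put
\[
\mathcal M=\{z\in\Z^S\mid\mathrm{wt}(z)=0\}.
\]

\begin{Lemma}\label{nozero}
No nonzero $z\in\mathcal M\cap\N^S$ has bounded length.
\end{Lemma}
\Proof
Suppose that $z$ does, and put $e=2|z|$. Choose a small
$\lambda\to\infty$, of the parity of $n$, such that every small sum of
$e$ elements of $S$ is $o(\lambda)$.

Take $2z_s$ copies of each $v_s$. Some multilinear covariant of spin
$\lambda$ sends these $e$ monomials to $v_0$. Indeed, from one pair
$v_s,v_s$ form the transvectant of spin $\max(2|s|,\lambda)$. From the
other pairs form powers of $x$ and of $y$, by (T2), and contract these
to a power of $x$ or $y$ of weight $-2s$. Then apply (T1).

Each $v_s$ equals $\pi_s(\theta)f$ for a polynomial $\pi_s$ of bounded
degree. Applying $\theta$ to one factor of $V_n^{\otimes e}$ preserves
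the total weight and changes the total spin by at most 1. So the weight
0 occurs in a covariant $G$ of $f$ of degree $e$ and spin
$\lambda+O(1)$. Then $G$ is not unstable at $x=0$ or at $y=0$. All its
weights are $o(\lambda)$, so it has only $o(\lambda)$ other roots. Thus
$G$ is low and semistable, contrary to Lemma \ref{low}.
\qed

\begin{Lemma}\label{realize}
Let $z\in\mathcal M$ with $|z|\to\infty$, and suppose that
$z_s\ge\gamma|z|$ for all $s\in S$ and a constant $\gamma>0$. Then
$|z|\in D$.
\end{Lemma}
\Proof
Choose $o\in\N^S$ with $|o|=e_0$ and $\mathrm{wt}(o)=\alpha/2$; this is
possible since $x^\alpha$ is a covariant. Let $z'\in\N^S$ have bounded
length. The weight $\mathrm{wt}(z')$ occurs in $f^{\otimes|z'|}$, hence
in a covariant of degree $|z'|$. By Proposition \ref{sparse} there is a
covariant of degree $|o+z'|$ and lowest weight $\mathrm{wt}(o+z')$. This
weight is nonzero, by Lemma \ref{nozero}.

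Fix $j>4e_0/\gamma$, and put $u=\lfloor\gamma|z|/2e_0\rfloor$. Write
$z-uo$ as a sum of unit vectors $\varepsilon_s$ and vectors
$j\varepsilon_s$, using each at least twice and each $\varepsilon_s$ at
most $j+1$ times. This takes at most $u-2$ terms. So $z$ is a sum of
vectors $o$, $o+\varepsilon_s$ and $o+j\varepsilon_s$, each used at
least twice. Apply Lemma \ref{contract}.
\qed

\subsection{Counting lattice points}
We now reach a contradiction. Put $q=|S|$. The lattice $\mathcal M$ has
rank $q-1$ and covolume $O(n)$. Since $a$ is big, $S$ has big elements
of both signs. So the real span of $\mathcal M$ contains a vector $z^*$
whose coordinates are bounded and at least 1.

Suppose that the last successive minimum of $\mathcal M$ is small. Then
there is a small $R\to\infty$ and a point of $\mathcal M$ within $o(R)$
of $Rz^*$. By Lemma \ref{realize} this gives a small element of $D$,
which is impossible.

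So the last minimum is big. By Minkowski's second theorem the other
$q-2$ minima are bounded. The corresponding vectors span a saturated
sublattice $\mathcal M_1$ that does not depend on $n$. Let
$\psi:\mathcal M\to\Z$ be a surjection with kernel $\mathcal M_1$, and
extend it linearly. The distance between the hyperplanes $\psi=0$ and
$\psi=1$ is big.

Consider the cone of nonnegative real vectors of weight zero. By Lemma
\ref{nozero} it meets $\psi=0$ only in the origin. So we may assume that
$\psi$ is positive on the rest of it. Each extreme ray of the cone is
supported on two weights $-s<0<s'$. It contains the lattice point with
coordinates $\kappa s'$ and $\kappa s$, which has length
$\kappa(s+s')\le\kappa n$ and $\psi\ge1$. Therefore
\begin{equation}\label{convex}
|z|\le\kappa n\,\psi(z)\qquad\mbox{on the whole cone.}
\end{equation}

Suppose that the length vanishes on $\mathcal M_1$. Then the vectors
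$(1)_{s\in S}$ and $(s)_{s\in S}$ span the orthogonal complement of
$\mathcal M_1$, a fixed rational plane. So the vector
$(s-\min S)_{s\in S}$ is an integer multiple of a fixed integer vector.
The multiplier $t$ is big, because $\max S-\min S$ is big. All weights
of $f$ are congruent modulo $t$, so $\Gamma$ contains a cyclic group of
order $t$. This contradicts Lemma \ref{rank}.

So there is a fixed $z_1\in\mathcal M_1$ with $|z_1|<0$. The ray through
$z^*$ meets $\psi=1$ in a point $Rz^*$, where $R$ is big. Choose
$z_0\in\mathcal M$ with $\psi(z_0)=1$ at bounded distance from that
point. Lemma \ref{realize} applies to $z_0+jz_1$ for $0\le j\le cn$, if
the constant $c>0$ is small enough. The lengths of these points are
distinct elements of $D$. By (\ref{convex}) they are at most
$\kappa n-j$. So $D$ has unboundedly many elements in $[1,N]$, whereas
it has fewer than $r$.

This contradiction proves Theorem \ref{count}, and with it Theorem
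\ref{main}. \qed

\end{document}
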